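\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathfrak{M}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\graph}{\operatorname{graph}}

\begin{document}

\title{\textbf{Limit interfaces of stable Allen--Cahn solutions:
anisotropic regularity and regularity up to the boundary}}
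\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tonegawa and Wickramasekera proved that stable solutions of the Allen--Cahn equation concentrate on smooth minimal hypersurfaces, apart from a small singular set. Their proof rests on a regularity theory for stable varifolds that uses the monotonicity formula throughout. Here we prove the corresponding result for anisotropic energies, which have no such formula. For any even elliptic integrand on a manifold of dimension $n+1\geq 3$, the limit interface of critical points with bounded energy and Morse index is a smooth embedded anisotropic minimal hypersurface, of arbitrary multiplicity, away from a closed set of dimension $\leq n-2$ (Theorem~\ref{thm:aniso}).

We also treat the isotropic equation with the Neumann condition. There the limit interface is smooth up to the boundary away from a set of dimension $\leq n-7$, with no convexity assumption on the boundary (Theorem~\ref{thm:neumann}).

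Both results are deduced from a non-variational sheeting theorem (Theorem~\ref{thm:sheeting}), in which nothing is assumed about the size of the singular set.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{BW} Bellettini and Wickramasekera, building on \cite{Wic}, obtained a regularity and compactness theory for stable codimension $1$ integral varifolds with prescribed mean curvature. The singular set is not assumed to be small. At the centre of the theory are sheeting theorems, established by induction on the multiplicity, and two of their features are the starting point of this paper:
\begin{itemize}
\item[(i)] embeddedness is replaced by a structural hypothesis whose effect is to order the sheets, which may touch but may not cross;
\item[(ii)] the varifold need not be a critical point of any functional, and stability is needed only in the form of Schoen's inequality, with ambient test functions and the ambient gradient (\cite[Theorems 5.1 and 9.1]{BW}).
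\end{itemize}
A principal application of \cite{Wic} is the theorem of Tonegawa and Wickramasekera \cite{TW} on the regularity of limits of stable solutions of the Allen--Cahn equation. It underlies Guaraco's construction of min-max minimal hypersurfaces \cite{Gua}.

In the present paper we settle two problems to which \cite{TW} does not apply. The first concerns \emph{anisotropic} energies. De Rosa and Pigati \cite{DRP} showed that anisotropic Allen--Cahn solutions with bounded energy and index converge to an integral varifold that is stationary for the associated anisotropic area. To our knowledge the regularity of this varifold has remained open. Anisotropic area has no monotonicity formula, so densities, tangent cones and the Hardt--Simon inequality, on which \cite{Wic} and \cite{BW} depend, are unavailable. The second problem is regularity \emph{at the boundary} under the Neumann condition. Li, Parise and Sarnataro proved that the limit interface is integral up to the boundary \cite{LPS1}. For stable solutions they proved that it is a curvature varifold with boundary and has no classical tangent cones there \cite{LPS2}. They defer boundary regularity to future work.

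Our method is to find versions of (i) and (ii) that survive the limit $\eps\to0$ and that suffice without monotonicity. For (i), the limit interface is approximated by level sets, which are embedded and have bounded curvature in $L^2$. We show that this orders the sheets in a way compatible with second derivatives (Lemma~\ref{lem:order}). For (ii), the level sets are not minimal and do not satisfy Schoen's inequality. They satisfy a degenerate form of it, in which one entry of the second fundamental form is missing, and the equation restores that entry in the limit. The sheeting theorem is then proved by following two quantities through the scales, the tilt and the mean distance between the extreme sheets. Either the tilt decays forever, or the distance grows so much faster than the tilt that the varifold disconnects while it is still flat.

As regards earlier work, sheeting theorems for stable hypersurfaces whose singular set is known to be small are due to Schoen and Simon \cite{SS} and, for elliptic integrands, to Allard \cite{All83}. Stable free boundary minimal hypersurfaces are studied in \cite{BLPS}. Anisotropic min-max hypersurfaces were constructed by the Almgren--Pitts method in \cite{DD,DDL}. In Section~\ref{sec:AC} we use the stability inequality of Sternberg and Zumbrun \cite{SZ}. We also use Tonegawa's observations \cite{Ton} that it bounds the discrepancy in $W^{1,1}$ and gives the limit a second fundamental form. A tangential form of that inequality, of the kind we need, has been used by Florit-Simon and Serra \cite{FS}. The induction on the multiplicity follows the pattern of \cite{Wic,BW}, but none of the regularity theorems of those papers is invoked.

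\subsection{The energy and other definitions}

Let $N$ be a smooth Riemannian manifold of dimension $n+1$, with $n\geq2$. Let $W\geq0$ be a smooth double-well potential: $W(\pm1)=0$, $W''(\pm1)>0$, and the only critical point of $W$ in $(-1,1)$ is a non-degenerate maximum. Put $w=\sqrt{2W}$ and $c_W=\int_{-1}^1w$.

\begin{df}[\textit{Elliptic integrand}]
An elliptic integrand is a function $F:T^*N\to[0,\infty)$ that is even and $1$-homogeneous on each fibre, and such that, off the zero section, $F$ is smooth and $F^2$ has positive definite fibre Hessian. A varifold $V$ is \emph{$F$-stationary} if it is critical for $\int F(X,\nu)\,d\|V\|$ under compactly supported ambient deformations. Here $\nu$ is a unit normal. A smooth $F$-stationary hypersurface is called \emph{$F$-minimal}.
\end{df}

\begin{df}[\textit{Critical points and Morse index}]
A critical point of
\[
\mathcal E_\eps(u)=\int_N\frac\eps2F(X,du)^2+\frac{W(u)}\eps
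\]
is a weak solution $u:N\to[-1,1]$ of its Euler--Lagrange equation. Its \emph{Morse index} is the largest dimension of a subspace of $C^1_c(\{du\neq0\})$ on which the second variation is negative definite. It is \emph{stable} in an open set if its index there is $0$. When $\partial N\neq\emptyset$, test functions are not required to vanish on $\partial N$.
\end{df}

We work in $\{du\neq0\}$ because $F^2$ need not be $C^2$ at the origin. Admitting more test functions can only increase the index.

\begin{df}[\textit{Limit interface}]
Let $u_j$ be critical points of $\mathcal E_{\eps_j}$ with $\eps_j\to0$, and let $M_{j,t}=\{u_j=t,\ du_j\neq0\}$. A limit interface is any subsequential limit $V$ of the varifolds
\[
V_j=c_W^{-1}\int_{-1}^1w(t)\,|M_{j,t}|\,dt .
\]
\end{df}

\subsection{Regularity for anisotropic energies}

\begin{thm}[\textbf{regularity: elliptic integrands}]\label{thm:aniso}
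Let $\partial N=\emptyset$ and let $F$ be an elliptic integrand. Let $u_j$ be critical points of $\mathcal E_{\eps_j}$, with $\eps_j\to0$, such that:
\begin{itemize}
\item[(a)] on each compact set, the energies of the $u_j$ are uniformly bounded;
\item[(b)] each $u_j$ has Morse index at most $k_0$.
\end{itemize}
Then every limit interface $V$ is integral and $F$-stationary, and there is a closed set $\Sigma\subset\spt\|V\|$ with $\dim_{\Hc}\Sigma\leq n-2$ such that:
\begin{itemize}
\item[(i)] $\spt\|V\|\setminus\Sigma$ is a smooth embedded $F$-minimal hypersurface, on which the multiplicity of $V$ is locally constant;
\item[(ii)] if $n=2$ then $\Sigma$ has at most $k_0$ points;
\item[(iii)] if $n\geq3$ then $\Hc^{n-2}(\Sigma\cap\{\Theta_*<\infty\})=0$, where $\Theta_*$ is the lower $n$-density of $\|V\|$.
\end{itemize}
\end{thm}

Integrality and stationarity are due to \cite{DRP}; we obtain them again along the way. The theorem applies in particular to limits of min-max solutions.

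\subsection{Regularity up to the boundary}

When $F(X,p)=|p|$, critical points solve $\eps^2\Delta u=W'(u)$ and have zero normal derivative on $\partial N$.

\begin{thm}[\textbf{regularity: Neumann condition}]\label{thm:neumann}
Let $N$ have smooth boundary, let $F(X,p)=|p|$, and let $u_j$ satisfy (a) and (b) of Theorem~\ref{thm:aniso}. For every limit interface $V$ there is a closed set $\Sigma$, empty if $n\leq6$ and with $\dim_{\Hc}\Sigma\leq n-7$ otherwise, with the following property. Near each $Z\in\spt\|V\|\setminus\Sigma$, the varifold $V$ is a constant multiple of a smooth embedded minimal hypersurface $M\subset N$. If $Z\in\partial N$, then one of the following holds near $Z$:
\begin{itemize}
\item[(i)] $\partial M=M\cap\partial N$, and $M$ meets $\partial N$ orthogonally;
\item[(ii)] $M$ has no boundary, and it is tangent to $\partial N$ at $Z$.
\end{itemize}
\end{thm}

\subsection{An abstract regularity theorem}

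We now work in $\R^{n+1}$, with points $X=(x,h)\in\R^n\times\R$. Hyperplanes through the origin are identified with orthogonal projections. We write $P$ for the tangent plane, $A$ for the second fundamental form, $D$ for the ambient gradient and $\nabla$ for the tangential gradient. The plane $\{h=a\cdot x\}$ is denoted by $P_a$, and $a$ is its \emph{slope}.

\begin{df}[\textit{Embedded approximation}]\label{df:approx}
An embedded approximation of a varifold $V$ in an open set $O$ is a sequence of embedded $C^2$ hypersurfaces $M_j\subset O$, with locally Lipschitz functions $\zeta_j:M_j\to[0,1]$ whose supports are closed in $O$, such that $\zeta_j|M_j|\to V$ in $O$ and, for each compact $K\subset O$,
\[
\int_{M_j\cap K}|\nabla\zeta_j|\to0,\qquad
\limsup_j\int_{M_j\cap K}\zeta_j|A_j|^2<\infty .
\]
\end{df}

An integral varifold with an embedded approximation has a generalised second fundamental form $A$ (see Section~\ref{sec:prelim}).

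\begin{df}[\textit{The class $\Sc_{\lambda,\kappa}$}]\label{df:class}
Let $\lambda\in(0,1]$, $\kappa\geq0$, and let $U\subset\R^{n+1}$ be open. An integral $n$-varifold $V$ in $U$ belongs to $\Sc_{\lambda,\kappa}(U)$ if the following hold, norms being taken in $L^2(\|V\|)$.
\begin{itemize}
\item[(S1)] For each $\varphi\in C^1_c(U)$ there is an embedded approximation of $V$ in $\{\varphi\neq0\}$ with
\[
\limsup_j\int_{M_j}\zeta_j|A_j|^2\varphi^2\leq\lambda^{-1}\big(\|D\varphi\|+\kappa\|\varphi\|\big)^2 .
\]
\item[(S2)] We have $|\tr(\Psi(X,P)A)|\leq\kappa$ almost everywhere, for some symmetric matrices $\Psi(X,S)$ with $\lambda\leq\Psi\leq\lambda^{-1}$ and
$|\Psi(X,S)-\Psi(X',S')|\leq\kappa|X-X'|+\lambda^{-1}|S-S'|$.
\item[(S3)] For each $\varphi\in C^1_c(U)$ and each hyperplane $S$,
\[
\lambda\int|A|^2\varphi^2\,d\|V\|\leq\int|P-S|^2|D\varphi|^2\,d\|V\|
+\kappa\|\varphi\|\big(\|D\varphi\|+\kappa\|\varphi\|\big).
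\]
\end{itemize}
\end{df}

Here (S1) is the structural hypothesis and (S3) is Schoen's inequality. The class increases with $\kappa$ and is invariant under rigid motions. The dilation $X\mapsto X/r$ replaces $\kappa$ by $\kappa r$.

\begin{thm}[\textbf{Sheeting Theorem}]\label{thm:sheeting}
Given $\Lambda>0$ and $\delta\in(0,1/4)$ there is $\eps_0=\eps_0(n,\lambda,\Lambda,\delta)>0$ with the following property. Suppose that $V\in\Sc_{\lambda,\kappa}(B^n_1\times(-1,1))$ has mass at most $\Lambda$ and support in $\{|h|\leq1/2\}$, and that
\[
\int|P-P_0|^2\,d\|V\|+\kappa<\eps_0 .
\]
Then in $B^n_{1/2}\times(-1,1)$ we have $V=\sum_{i=1}^Q|\graph u_i|$ for some $Q\geq0$, where $u_1\leq\dots\leq u_Q$ belong to $W^{2,2}(B^n_{1/2})$ and $|Du_i|\leq\delta$.
\end{thm}

A point of $\spt\|V\|$ is a \emph{sheeted point} if near it, in suitable orthonormal coordinates, $V$ is a finite sum of graphs of ordered Lipschitz functions of class $W^{2,2}$. The remaining points of $\spt\|V\|$ form a closed set $\Sigma(V)$.

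\begin{thm}[\textbf{regularity and compactness}]\label{thm:abstract}
\mbox{}
\begin{itemize}
\item[(i)] If $V\in\Sc_{\lambda,\kappa}(U)$ then $\dim_{\Hc}\Sigma(V)\leq n-2$ and $\Hc^{n-2}(\Sigma(V)\cap\{\Theta_*<\infty\})=0$. If $n=2$ then $\Sigma(V)=\emptyset$.
\item[(ii)] If $V_k\in\Sc_{\lambda,\kappa_k}(U)$ have locally uniformly bounded mass and $\kappa_k\to\kappa$, then a subsequence converges to a member of $\Sc_{\lambda,\kappa}(U)$. The supports converge locally in Hausdorff distance.
\end{itemize}
\end{thm}

\subsection{Remarks on the regularity theorems}

\begin{rem}[\textit{The size of $\Sigma$}]
The bound $n-7$ is not to be expected in Theorem~\ref{thm:aniso}, since $F$-minimising cones can be singular when $n=3$ \cite{Mor}. For minimisers \cite{SSA} and for Almgren--Pitts solutions \cite{DDL} the singular set is $\Hc^{n-2}$-null, and in both settings the mass ratios are bounded. We reach that conclusion wherever the lower density is finite, but we do not prove that it is finite everywhere. For the same reason we do not remove the points in Theorem~\ref{thm:aniso}(ii).
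\end{rem}

\begin{rem}[\textit{The isotropic case}]
In the interior of $N$, Theorem~\ref{thm:neumann} is the result of \cite{TW,Gua}, of which we obtain a proof independent of \cite{Wic}. At the boundary we use one result of \cite{LPS2}, stated at the end of Section~\ref{sec:proofs}. It is needed only in alternative (ii), to show that the sheets are minimal where they lie on $\partial N$.
\end{rem}

\section{Preliminaries}\label{sec:prelim}

Put $\gamma=n/(n-1)$. For an integral varifold $V$, let $\Mc$ be the set of points at which $V$ has an approximate tangent plane with positive integer multiplicity $\theta$.

\subsection{Curvature varifolds: classical results}

On a hypersurface with unit normal $\nu$ we have $A=\nabla\nu$, and the mean curvature vector is $\vec H=-(\tr A)\nu$. The tensor $\nabla P$ carries the same information as $A$. We use only expressions that are unchanged when $(A,\nu)$ is replaced by $(-A,-\nu)$.

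Suppose that $V$ is integral and has an embedded approximation. Passing to the limit in the divergence theorem on $M_j$ shows that $V$ is a curvature varifold in the sense of Hutchinson \cite{Hut}. This means that there is $A\in L^2_{\rm loc}(\|V\|)$, determined by $V$, such that
\begin{equation}\label{eq:curv}
\int\big(\nabla\Phi+\Phi\vec H\big)\,d\|V\|=0
\qquad\text{for all }\Phi=\Phi(X,P)\text{ of class }C^1_c ,
\end{equation}
where $\nabla\Phi$ is computed by the chain rule from $\nabla P$. We shall use two facts.
\begin{itemize}
\item Integrals of expressions linear in $A$, with coefficients continuous in $(X,P)$ and of compact support, converge along the approximation. Integrals of non-negative quadratic expressions are lower semicontinuous. The same holds along convergent sequences of curvature varifolds with $A$ bounded in $L^2_{\rm loc}$ \cite{Hut}.
\item The function $P$ is approximately differentiable almost everywhere on $\Mc$, and its approximate gradient is the tensor $\nabla P$ in \eqref{eq:curv} \cite[Section 5]{Man}. In particular $A=0$ almost everywhere on $\{P=S\}$, for each $S$.
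\end{itemize}

\begin{lem}[\textbf{Sobolev inequality}]\label{lem:sob}
Let $V$ be an integral curvature varifold and let $f=\Phi(X,P)\geq0$ with $\Phi\in C^1_c$. Then
\[
\|f\|_{L^\gamma(\|V\|)}\leq C(n)\int\big(|\nabla f|+|A|f\big)\,d\|V\| .
\]
\end{lem}

\begin{proof}
Allard's isoperimetric inequality \cite[7.1]{All72} states that a compactly supported varifold $V'$ satisfies
$\|V'\|(\{\Theta\geq1\})\leq C\|V'\|(\R^{n+1})^{1/n}\|\delta V'\|(\R^{n+1})$.
Apply it to $V_t=\chi(f/t)V$, where $\chi$ increases smoothly from $0$ to $1$ on $[1,2]$. Using \eqref{eq:curv} and $\gamma=1+\gamma/n$, we get
\[
t^\gamma\|V\|(\{f\geq2t\})\leq C\Big(\int f^\gamma\Big)^{1/n}
\Big(\int_{\{t<f<2t\}}|\nabla f|+t\int_{\{f>t\}}|A|\Big).
\]
Now sum over $t=2^k$, $k\in\mathbb Z$.
\end{proof}

\begin{lem}\label{lem:planes}
An integral curvature varifold with $A=0$ is locally a finite sum of hyperplanes.
\end{lem}

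\begin{proof}
Work in $B_1$, with finite mass. By \eqref{eq:curv}, the restriction of $V$ to $\{P\in\mathcal B\}$ is stationary for every Borel set $\mathcal B$ of hyperplanes. If it has mass in $B_{1/2}$, its total mass is at least $\omega_n2^{-n}$, by monotonicity. So only finitely many planes $S$ occur in $B_{1/2}$. The part of $V$ on $\{P=S\}$ is stationary, so its weight is invariant under translations along $S$. Being integral, it is a locally finite sum of translates of $S$.
\end{proof}

\subsection{Lower mass bounds and compactness}

\begin{lem}\label{lem:lower}
If $V\in\Sc_{\lambda,\kappa}(U)$, $Z\in\spt\|V\|$, $B_r(Z)\subset U$ and $\kappa r\leq1$, then $\|V\|(B_r(Z))\geq c(n,\lambda)r^n$. Consequently $\Hc^n(\spt\|V\|\setminus\Mc)=0$.
\end{lem}

\begin{proof}
By (S1), $\|A\varphi\|\leq C(\|D\varphi\|+\kappa\|\varphi\|)$. Let $m_k=r^{-n}\|V\|(B_{r_k}(Z))$, where $r_k=r(1+2^{-k})/2$. Lemma~\ref{lem:sob}, applied to the square of a cut-off function, gives $m_{k+1}\leq(C2^km_k)^\gamma$. If $m_0$ were small enough we would have $m_k\to0$, and hence $\|V\|(B_{r/2}(Z))=0$.
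\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}(ii)]
By (S1) the second fundamental forms are bounded in $L^2_{\rm loc}$. Allard's compactness theorem \cite{All72} therefore gives an integral limit. A diagonal choice of approximations gives (S1) for it. A subsequence of the $\Psi_k$ converges locally uniformly, so (S2) passes to the limit by weak convergence of $A$, and (S3) by lower semicontinuity. The supports converge by Lemma~\ref{lem:lower}.
\end{proof}

\section{Local consequences of the structural hypothesis}

Let $\pi(x,h)=x$. Let $B\subset\R^n$ be a ball, let $\ell(x,h)=h-a\cdot x$ with $|a|\leq1$, and let $\Kc=\{x\in\overline B,\ |\ell|\leq R\}$. In this section $V$ is an integral varifold whose support does not meet $\Kc\cap\{|\ell|=R\}$. We assume that it has an embedded approximation in a neighbourhood of $\Kc$ with
\[
\limsup_j\int_{M_j\cap\Kc}\zeta_j|A_j|^2\leq\Lambda_0 .
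\]

Fix $L>0$. Call a plane \emph{steep} if it is vertical or has slope of length at least $L$. Let $T$ be the set of points of $\Mc\cap\Kc$ whose tangent plane is steep. Fix a smooth function $f$ of the plane, with values in $[0,1]$, equal to $1$ on planes that are not steep and to $0$ on planes that are vertical or have slope of length at least $L+\frac12$. Define
\[
\mathfrak n(x)=\sum_{X\in\Mc\cap\Kc,\ \pi(X)=x}\theta(X)f(P(X)).
\]
For $x\notin\pi(T)$ this is the number of points over $x$, counted with multiplicity.

Given an integer $Q\geq1$, let $G=\{x\in B\setminus\pi(T):\mathfrak n(x)=Q\}$. For $x\in G$ let $u_1(x)\leq\dots\leq u_Q(x)$ be the heights of the points over $x$, and let $p_i(x)$ be the slope of $P$ at $(x,u_i(x))$. Let $\mathsf A_i(x)$ be the Hessian of a function whose graph has the same tangent plane and second fundamental form as $V$ at that point.

\begin{lem}[\textbf{ordered sheets}]\label{lem:order}
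With $C=C(n,B,R,L)$ we have:
\begin{itemize}
\item[(i)] $|D\mathfrak n|(B)\leq C\int_T|A|\,d\|V\|$;
\item[(ii)] $u_i$ and $p_i$ extend to functions in $BV(B)$, bounded by $C$, such that
\begin{equation}\label{eq:order}
|Du_i-p_i\,dx|(B)+|Dp_i-1_G\mathsf A_i\,dx|(B)
\leq C\Lambda_0^{1/2}\big(\|V\|(T)+|B\setminus G|\big)^{1/2}.
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
\textit{Step 1: the approximating fibres.}
Choose $\chi\in C^1_c((-R,R))$, $0\leq\chi\leq1$, with $\chi(\ell)=1$ near $\spt\|V\|\cap\Kc$. On $M_j\cap\Kc$ put $\xi=\zeta_j\chi(\ell)f(P)$. The support of $\xi$ is compact, and $\pi$ is a local diffeomorphism near it. Since $M_j$ is embedded, over a small neighbourhood of any point of $B$ this support is contained in finitely many \emph{disjoint} $C^2$ graphs $y_1<\dots<y_m$, with $|Dy_l|\leq L+1$. Write $\xi_l(x)=\xi(x,y_l(x))$, and define
\[
m^j_x=\sum_l\xi_l(x)\,\delta_{(y_l(x),Dy_l(x))},\qquad e_j(x)=\sum_l|D\xi_l(x)| .
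\]
These do not depend on the local choice of graphs. The integrals of $|\nabla\zeta_j|$ and $\zeta_j|\nabla\chi(\ell)|$ over $M_j\cap\Kc$ tend to zero, and $f$ varies only on steep planes. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:beta}
\limsup_j\int_Be_j\,dx\leq C\beta,\qquad\beta=\Lambda_0^{1/2}\|V\|(T)^{1/2}.
\end{equation}

Let $m_x$ be the corresponding measure for $V$, with weights $\theta f(P)$. Its total mass is $\mathfrak n(x)$. For $\Phi\in C^1(\R\times\R^n)$ the functions $x\mapsto\int\Phi\,dm^j_x$ are bounded in $W^{1,1}(B)$. By the area formula and varifold convergence they converge to $\int\Phi\,dm_x$ as distributions, and hence in $L^1$. After passing to a subsequence, $m^j_x\to m_x$ weakly for almost every $x$.

Take $\Phi=1$, and pair the derivative $\sum_lD\xi_l$ with a test function. Up to terms that tend to zero, the result is an integral over $M_j$ that is linear in $A_j$, with continuous coefficients which vanish unless the plane is steep. Passing to the limit gives (i).

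\smallskip
\textit{Step 2: the $i$th sheet.}
We select the $i$th unit of mass of $m^j_x$, counting from below. Let
\[
s_l=\xi_1+\dots+\xi_l,\qquad
\tau_i(s)=\min\{(s-i+1)^+,1\},\qquad
\omega_{il}=\tau_i(s_l)-\tau_i(s_{l-1}),
\]
with $s_0=0$. Then $0\leq\omega_{il}\leq\xi_l$ and $\sum_l\omega_{il}\leq1$. At almost every $x$, the derivative of $\tau_i(s_l)$ is $Ds_l$ if $i-1<s_l<i$, and is zero otherwise. The indices $l$ with $i-1<s_l<i$ form an interval. Hence $D\omega_{il}$ equals $D\xi_l$ or $0$, except for at most two values of $l$, for which its length is at most $e_j$. Thus
\[
\sum_l|D\omega_{il}|\leq3e_j .
\]
The expressions
\[
u_i^j=\sum_l\omega_{il}\,y_l,\qquad
p_i^j=\sum_l\omega_{il}\,Dy_l,\qquad
\mathsf A^j_i=\sum_l\omega_{il}\,D^2y_l
\]
are well defined on $B$. The first two are bounded and locally Lipschitz, and
\[
|Du^j_i-p^j_i|+|Dp_i^j-\mathsf A_i^j|\leq Ce_j,\qquad
\limsup_j\int_B|\mathsf A_i^j|^2\leq C\Lambda_0 .
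\]
Along a subsequence, $u_i^j\to\tilde u_i$ and $p_i^j\to\tilde p_i$ almost everywhere, and $\mathsf A^j_i\to\tilde{\mathsf A}_i$ weakly in $L^2$. By \eqref{eq:beta},
\begin{equation}\label{eq:tilde}
|D\tilde u_i-\tilde p_i\,dx|(B)+|D\tilde p_i-\tilde{\mathsf A}_i\,dx|(B)\leq C\beta .
\end{equation}

\smallskip
\textit{Step 3: identification of the limit.}
For almost every $x\in G$ we have $m_x^j\to m_x=\sum_i\delta_{(u_i(x),p_i(x))}$. The measure $\sum_l\omega_{il}\delta_{(y_l,Dy_l)}$ lies below $m_x^j$ and has mass tending to $1$. By convergence of quantiles its heights concentrate at $u_i(x)$. At that height $m_x$ has only the slope $p_i(x)$, because a point of $\Mc$ has one tangent plane. Therefore $\tilde u_i=u_i$ and $\tilde p_i=p_i$ almost everywhere on $G$.

The density of the absolutely continuous part of $D\tilde p_i$ is the approximate differential of $\tilde p_i$ \cite[Theorem 3.83]{AFP}. Up to a null set, $G$ is a countable union of sets on which $u_i$ agrees with a $C^1$ function. By the approximate differentiability of $P$, this density equals $\mathsf A_i$ almost everywhere on $G$. So \eqref{eq:tilde} gives $\int_G|\tilde{\mathsf A}_i-\mathsf A_i|\leq C\beta$. Finally $\int_{B\setminus G}|\tilde{\mathsf A}_i|\leq C\Lambda_0^{1/2}|B\setminus G|^{1/2}$, and (ii) follows.
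\end{proof}

\begin{cor}[\textbf{sheets do not cross}]\label{cor:cross}
If $V\in\Sc_{\lambda,\kappa}(U)$ and $A=0$, then near each point of its support $V$ is a multiple of a single hyperplane.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:planes}, near the point $V$ is a finite sum of hyperplanes through it. Choose a vertical direction transverse to all of them, choose $L$ larger than their slopes, and take a thin cylinder $\Kc$. Then $T=\emptyset$ and $G$ has full measure. By \eqref{eq:order}, $u_1$ and $u_Q$ are affine. They are the minimum and the maximum of finitely many affine functions that agree at the centre, so those functions coincide.
\end{proof}

\section{Proof of the abstract regularity theorems}

\subsection{The excess and the gap}

Let $V\in\Sc_{\lambda,\kappa}(U)$. After enlarging $\kappa$ slightly we may assume that $\kappa>0$. For $Z=(x_0,h_0)$, $r>0$ and $|a|\leq1$, put $\ell=h-h_0-a\cdot(x-x_0)$ and
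\[
C_r(Z,a)=\{|x-x_0|<r,\ |\ell|<r\}.
\]
If this cylinder lies in $U$, the \emph{excess} $E$ and the \emph{gap} $\mathsf D$ of $V$ in it are defined by
\[
E^2=r^{-n}\int_{C_r(Z,a)}|P-P_a|^2\,d\|V\|+\kappa r,\qquad
\mathsf D=r^{-n-1}\int_{B^n_{r/2}(x_0)}\osc(x)\,dx .
\]
Here $\osc(x)$ is the diameter of $\spt\|V\|\cap C_r(Z,a)\cap\pi^{-1}(x)$, taken to be $0$ if this set is empty. Note that $\mathsf D\leq\omega_n$. We say that $V$ is \emph{$q$-sheeted in $C_r(Z,a)$} if $Z\in\spt\|V\|$ and
\[
\spt\|V\|\cap C_r(Z,a)\subset\{|\ell|\leq r/2\},\qquad
\int_{C_r(Z,a)}|\nu\cdot e_{n+1}|\,d\|V\|\leq(q+\tfrac12)\omega_nr^n .
\]
The mass in the cylinder is then at most $C(n)(q+E^2)r^n$.

Suppose that $V_k\in\Sc_{\lambda,\kappa_k}(C_1(0,a_k))$ have bounded mass, support in $\{|\ell|\leq1/2\}$ and excess tending to $0$, and that $a_k\to a$. By Theorem~\ref{thm:abstract}(ii), a subsequence converges, together with the supports, to a varifold with $P\equiv P_a$ and hence $A=0$. By Corollary~\ref{cor:cross},
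\begin{equation}\label{eq:flatlimit}
V_k\to\sum_{i=1}^Q|P_a+c_ie_{n+1}|\qquad\text{over }B_1^n ,
\end{equation}
for some $Q\geq0$ and some constants $c_i$.

\begin{lem}[\textbf{dichotomy}]\label{lem:dich}
There are $C_0\geq1$ and $c_0\in(0,1)$, depending only on $n,\lambda,q$, with the following property. For all $\vartheta\in(0,1/8)$ and $\eta>0$ there is $\eps_1>0$ such that, if $V\in\Sc_{\lambda,\kappa}(U)$ is $q$-sheeted in $C_r(Z,a)$ with $|a|\leq1/2$ and $E\leq\eps_1$, then one of the following holds:
\begin{itemize}
\item[(i)] $q\geq2$, and for some $\sigma\in(0,1)$ the varifold $V$ is $(q-1)$-sheeted in $C_{\sigma r}(Z,a)$, with excess at most $E^{1/2}$;
\item[(ii)] there is $a'$ with $|a'-a|\leq C_0E$ such that $V$ is $q$-sheeted in $C_{\vartheta r}(Z,a')$, and its excess and gap there satisfy
\begin{equation}\label{eq:step}
E'\leq C_0\big(\vartheta^{1/2}E+\min\{E,\mathsf D\}\big),\qquad
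\mathsf D'\geq c_0\vartheta^{-1}\mathsf D-\eta E .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Normalise so that $Z=0$ and $r=1$. Fix $\vartheta$ and $\eta$, and take any sequence $V_k$ as in the statement with $E_k\to0$. It suffices to show that (i) or (ii) holds along a subsequence, with $C_0$ and $c_0$ depending only on $n,\lambda,q$. Below, $C$ has the same dependence.

\smallskip
\textit{Step 1: splitting.}
We may assume \eqref{eq:flatlimit}. Then $Q\leq q$, and at least one $c_i$ vanishes because $0\in\spt\|V_k\|$. If fewer than $q$ of the $c_i$ vanish, then (i) holds for large $k$, with any fixed $\sigma$ that is small compared with the non-zero $|c_i|$. So assume that $Q=q$ and that all $c_i$ vanish. We omit the index $k$ from now on.

\smallskip
\textit{Step 2: approximation by ordered graphs.}
By (S3), and by Lemma~\ref{lem:sob} applied to $\varphi^2|P-P_a|^2$ with a cut-off function $\varphi$,
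\begin{equation}\label{eq:high}
\int_{C_{15/16}}|A|^2\,d\|V\|\leq CE^2,\qquad
\int_{C_{7/8}}|P-P_a|^{2\gamma}\,d\|V\|\leq CE^{2\gamma}.
\end{equation}
Apply Lemma~\ref{lem:order} with $B=B^n_{3/4}$, $R=3/4$, $L=2$ and $Q=q$. By (S1) we may take $\Lambda_0=C$. From \eqref{eq:high} we get $\|V\|(T)\leq CE^{2\gamma}$, and so $|D\mathfrak n|(B)\leq CE^{1+\gamma}$. The mean of $\mathfrak n$ tends to $q$, and $\mathfrak n$ is an integer outside $\pi(T)$. The Poincar\'e inequality therefore gives
\begin{equation}\label{eq:bad}
|B\setminus G|\leq CE^{1+\gamma}=o(E^2).
\end{equation}
In particular, the right side of \eqref{eq:order} is $o(E)$.

\smallskip
\textit{Step 3: the blow-up.}
Let $b_i$ be the mean of $u_i-a\cdot x$ over $B$. By \eqref{eq:order}, \eqref{eq:high} and \eqref{eq:bad}, the functions $(u_i-a\cdot x-b_i)/E$ and $(p_i-a)/E$ are bounded in $BV(B)$. Along a subsequence they converge in $L^1(B)$ to functions $v_i$ and $Dv_i$. The second convergence holds in $L^2(B)$ too. Indeed $(p_i-a)/E$ is bounded in $L^{2\gamma}(G)$, and tends to zero in $L^2(B\setminus G)$ by \eqref{eq:bad}. Moreover $\|Dv_i\|_{L^2(B)}\leq C$, and $1_G\mathsf A_i/E\to D^2v_i$ weakly in $L^2(B)$.

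On $G$, hypothesis (S2) reads $|\psi^{\alpha\beta}(\mathsf A_i)_{\alpha\beta}|\leq C\kappa\leq CE^2$. The coefficients $\psi^{\alpha\beta}$ are uniformly elliptic functions of the point and of $p_i$. Along a subsequence they converge in $L^2$ to a constant matrix $\psi_\infty$, which is the same for all $i$. Hence
\begin{equation}\label{eq:linear}
\psi_\infty^{\alpha\beta}D_{\alpha\beta}v_i=0\quad\text{in }B,\qquad i=1,\dots,q .
\end{equation}
Put $a'=a+E\,Dv_1(0)$, so that $|a'-a|\leq CE$. By \eqref{eq:flatlimit} and the convergence of the supports, for large $k$ the whole support over $B^n_\vartheta$ lies in $C_\vartheta(0,a')$, and $V$ is $q$-sheeted there. In particular the function $\osc$ is the same for both cylinders over $B^n_\vartheta$.

\smallskip
\textit{Step 4: the gap.}
By Lemma~\ref{lem:lower}, $\osc=u_q-u_1$ almost everywhere on $G$. By \eqref{eq:bad} we may therefore compute $\mathsf D$ and $\mathsf D'$ from $u_q-u_1$, with errors $o(E^2)$. We may assume that $(b_q-b_1)/E$ has a limit $d\in[0,\infty]$.

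If $d=\infty$, then $\mathsf D/E\to\infty$ and $\mathsf D'=(1+o(1))\vartheta^{-1}\mathsf D$. If $d<\infty$, then $(u_q-u_1)/E$ converges in $L^1(B)$ to $v=d+v_q-v_1$. This is a non-negative solution of \eqref{eq:linear}, and $\mathsf D/E\to\int_{B^n_{1/2}}v$. By the Harnack inequality,
\[
\lim\frac{\mathsf D'}E=\vartheta^{-n-1}\int_{B^n_{\vartheta/2}}v
\geq c_0\vartheta^{-1}\int_{B^n_{1/2}}v .
\]
In both cases the second inequality in \eqref{eq:step} holds for large $k$.

\smallskip
\textit{Step 5: the excess.}
If $d<\infty$, the ordering shows that each $v_i-v_1$ differs by a constant from a solution lying between $0$ and $v$. So in all cases interior estimates give
\[
|Dv_i-Dv_1(0)|\leq C\big(\vartheta+\min\{1,\lim\mathsf D/E\}\big)\quad\text{on }B^n_\vartheta .
\]
The part of $V$ over $B^n_\vartheta\setminus G$ has mass tending to zero, since by \eqref{eq:flatlimit} the $q$ sheets over $G$ account for all the mass in the limit. By \eqref{eq:high} and H\"older's inequality this part contributes $o(E^2)$ to $(E')^2$. Hence
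\[
\limsup\frac{(E')^2}{E^2}\leq C\vartheta^{-n}\sum_i\int_{B^n_\vartheta}|Dv_i-Dv_1(0)|^2+\vartheta .
\]
The first inequality in \eqref{eq:step} follows for large $k$.
\end{proof}

\subsection{The induction}

\begin{prop}\label{prop:point}
For each $q\geq1$ and $\delta\in(0,1/2)$ there is $\eps_2=\eps_2(n,\lambda,q,\delta)>0$ with the following property. If $V\in\Sc_{\lambda,\kappa}(U)$ is $q$-sheeted in $C_r(Z,a)$, with $Z\in\Mc$, $|a|\leq\frac12-\delta$ and $E\leq\eps_2$, then $P(Z)$ has slope within $\delta$ of $a$.
\end{prop}

\begin{proof}
We use induction on $q$; when $q=1$, alternative (i) of Lemma~\ref{lem:dich} does not occur. Put $\eta=1/(4C_0)$, and fix $\vartheta$ so small that $\vartheta^{1/2}\leq\eta$ and $c_0/\vartheta\geq4C_0^2+1$. Then \eqref{eq:step} gives the two implications
\begin{align}
\mathsf D<\eta E\quad&\Longrightarrow\quad E'\leq E/2,\label{eq:regI}\\
\mathsf D\geq\eta E\quad&\Longrightarrow\quad E'\leq2C_0E,\quad
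\mathsf D'\geq(2C_0)^2\mathsf D,\quad\mathsf D'\geq\eta E'.\label{eq:regII}
\end{align}
Apply Lemma~\ref{lem:dich} repeatedly at $Z$, for as long as its hypotheses and alternative (ii) hold. This produces $a_j$, $E_j$ and $\mathsf D_j$ at the radii $\vartheta^jr$, with $a_0=a$ and $E_0=E$.

Let $j_1$ be the first index, if there is one, with $\mathsf D_{j_1}\geq\eta E_{j_1}$. Up to $j_1$ we have $E_j\leq2^{-j}E$. From $j_1$ on, \eqref{eq:regII} applies at every step. So each index $j\geq j_1$ that is reached satisfies
\begin{equation}\label{eq:race}
E_j\leq(2C_0)^{j-j_1}E_{j_1},\qquad
(2C_0)^{2(j-j_1)}\eta E_{j_1}\leq\mathsf D_j\leq\omega_n .
\end{equation}
The second inequality bounds $(2C_0)^{j-j_1}$ by $CE_{j_1}^{-1/2}$. Summing the first, we obtain
\[
\sum_{i\leq j}E_i+|a_j-a|\leq CE^{1/2}
\]
for every index $j$ that is reached. If $\eps_2$ is small, the conditions $E_j\leq\eps_1$ and $|a_j-a|\leq\delta/2$ therefore never fail. The process can stop only through alternative (i).

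If it stops at $j$, then $V$ is $(q-1)$-sheeted in a cylinder with centre $Z$ and slope $a_j$, with excess at most $CE^{1/4}$. We conclude by the induction hypothesis, used with $\delta/2$. If it never stops, then \eqref{eq:race} shows that there is no index $j_1$. Hence $E_j\to0$ and $a_j$ converges to some $a_\infty$. Since $V$ has a tangent plane at $Z$, this plane is $P_{a_\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sheeting}]
Take a sequence $V_k$ satisfying the hypotheses with $\eps_0\to0$. It suffices to prove the conclusion along a subsequence. We may assume \eqref{eq:flatlimit} with $a=0$, and that $Q\geq1$, since otherwise the supports leave every compact set. Fix $\sigma<1/4$ smaller than half the distance between any two distinct planes in the limit. For large $k$, the varifold $V_k$ is $Q$-sheeted in $C_\sigma(Z,0)$ for every $Z\in\spt\|V_k\|$ with $|\pi(Z)|\leq3/4$, and the excess tends to zero uniformly in $Z$. By Proposition~\ref{prop:point}, the tangent plane has slope of length at most $\delta$ at every such $Z\in\Mc$.

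Apply Lemma~\ref{lem:order} with $B=B^n_{1/2}$, $R=3/4$ and $L=1$. Now $T=\emptyset$, so $\mathfrak n$ is constant, and equal to $Q$ for large $k$. Thus $G$ has full measure, and \eqref{eq:order} gives $Du_i=p_i$ and $Dp_i=\mathsf A_i\in L^2$. By the area formula, $V_k$ is the sum of the graphs.
\end{proof}

\begin{rem}\label{rem:tangent}
Suppose that a sequence of dilations of $V\in\Sc_{\lambda,\kappa}(U)$ about $Z\in\spt\|V\|$, with scales tending to zero, converges near the origin to a multiple of a hyperplane $S$. The supports converge too, so Theorem~\ref{thm:sheeting} applies. Hence $Z$ is a sheeted point, with graphs over $S$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}(i)]
Let $Z\in\spt\|V\|$. Suppose that, for some radii $r_k\to0$,
\begin{equation}\label{eq:goodpoint}
\sup_kr_k^{-n}\|V\|(B_{r_k}(Z))<\infty,\qquad
r_k^{2-n}\int_{B_{r_k}(Z)}|A|^2\,d\|V\|\to0 .
\end{equation}
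A subsequence of the dilations converges in $B_1$ to a member of $\Sc_{\lambda,0}(B_1)$ with $A=0$. By Corollary~\ref{cor:cross} and Remark~\ref{rem:tangent}, $Z$ is a sheeted point. The measure $|A|^2\|V\|$ is locally finite and absolutely continuous with respect to $\Hc^n$, so its $(n-2)$-density vanishes $\Hc^{n-2}$-almost everywhere. This proves that $\Hc^{n-2}(\Sigma(V)\cap\{\Theta_*<\infty\})=0$.

It remains to control the mass ratios. Take $Z=0$. The first variation identity for radial vector fields \cite[Section 17]{Sim} gives, for $s<r$,
\[
\frac{\|V\|(B_s)}{s^n}+\int_{B_r\setminus B_s}\frac{|X^\perp|^2}{|X|^{n+2}}\,d\|V\|
\leq\frac{\|V\|(B_r)}{r^n}+\frac1n\int_{B_r}\frac{|\vec H|\,|X^\perp|}{\max\{|X|,s\}^n}\,d\|V\| .
\]
Applying Young's inequality separately on $B_s$ and on $B_r\setminus B_s$, we obtain
\[
s^{-n}\|V\|(B_s(Z))\leq2r^{-n}\|V\|(B_r(Z))+C\,I(Z),\qquad
I(Z)=\int_{B_r(Z)}\frac{|A|^2\,d\|V\|}{|X-Z|^{n-2}} .
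\]
So \eqref{eq:goodpoint} holds whenever $I(Z)<\infty$ for some $r$. If $n=2$ this is true at every point. In general, for each $\alpha>0$, we have $\int_{B_s(Z)}|A|^2\,d\|V\|=O(s^{n-2+\alpha})$ outside an $\Hc^{n-2+\alpha}$-null set of points $Z$, and then $I(Z)<\infty$. Hence $\dim_{\Hc}\Sigma(V)\leq n-2$.
\end{proof}

\section{Local consequences of stationarity and stability}\label{sec:AC}

\subsection{Localisation to a chart}

In a chart $U\subset\R^{n+1}$ with volume element $b\,dX$, the energy density is
\[
\mathsf e=\eps K(X,Du)+\frac{b\,W(u)}\eps,\qquad K=\tfrac12bF^2 ,
\]
and the equation is $\eps\dv K_p(X,Du)=bW'(u)/\eps$. We put $\bF=bF$. From now on normals, lengths and Hausdorff measures are Euclidean. We treat two cases together.

\emph{Interior case.} The coefficients are smooth, with bounded derivatives. By standard elliptic theory $u\in C^{1,\alpha}_{\rm loc}\cap W^{2,2}_{\rm loc}$, and $u$ is smooth where $Du\neq0$.

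\emph{Boundary case.} Here $F$ is the Riemannian norm. We take Fermi coordinates, in which $\partial N$ is a hyperplane $\Gamma$, and extend the metric and $u$ by even reflection. The coefficients are Lipschitz, and smooth up to $\Gamma$ on each side. The extension of $u$ is a $C^2$ weak solution, and $Du$ is tangent to $\Gamma$ along $\Gamma$. If $u$ is stable then so is its extension, because the second variation is a sum of two non-negative terms, one from each side.

Throughout this section $u_j$ are \emph{stable} critical points in $U$ with bounded energy, and $V_j\to V$. In the boundary case $V$ denotes the limit for the reflected functions. Constants depend on $n$, $W$ and the coefficients, unless stated otherwise. We often omit the index $j$. On $\{Du\neq0\}$ we write
\[
\rho=|Du|,\qquad\nu=Du/\rho,\qquad P=I-\nu\otimes\nu,\qquad d\mu=\eps\rho^2\,dX .
\]
The symmetry of $D^2u$ gives
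\begin{equation}\label{eq:hess}
D\rho=(\partial_\nu\rho)\nu+O(\rho|D\nu|),\qquad
D^2u=(\partial_\nu\rho)\,\nu\otimes\nu+O(\rho|D\nu|).
\end{equation}
Since $K_{pp}(\nu,\nu)=bF(X,\nu)^2$, the equation becomes
\begin{equation}\label{eq:normal}
W'(u)/\eps=\eps F(X,\nu)^2\,\partial_\nu\rho+O\big(\eps\rho(1+|D\nu|)\big).
\end{equation}

\subsection{A degenerate Schoen inequality}

Let $S$ be a hyperplane with unit normal $e$. For $\nu\neq\pm e$, let $\Pi_S$ be the orthogonal projection onto $\{\nu,e\}^\perp$.

\begin{lem}\label{lem:stab}
For $\varphi\in C^1_c(U)$ put $\mathcal R=\|\varphi\|(\|D\varphi\|+\|\varphi\|)$, norms being taken in $L^2(\mu)$. Then
\begin{align}
\int|D\nu|^2\varphi^2\,d\mu&\leq C\big(\|D\varphi\|+\|\varphi\|\big)^2,\label{eq:SZ}\\
\int_{\{P\neq S\}}|\Pi_SD\nu|^2\varphi^2\,d\mu&\leq C\int|P-S|^2|D\varphi|^2\,d\mu+C\mathcal R .\label{eq:tang}
\end{align}
If $K(Z,p)=|p|^2/2$ and $\spt\varphi\subset B_r(Z)$ with $r$ small, then also
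\begin{equation}\label{eq:sharp}
\int|D\nu|^2\varphi^2\,d\mu\leq(1+Cr)\|D\varphi\|^2+C\mathcal R .
\end{equation}
\end{lem}

\begin{proof}
Let $O$ be either the identity or the projection $S$. Put $g=|O\,Du|$, and put $\omega=O\,Du/g$ where $g>0$. The function $g\varphi$ is admissible in the stability inequality, as the $W^{1,2}$ limit of $(g-s)^+\varphi$. So
\[
0\leq\int\eps K_{pp}\big(D(g\varphi),D(g\varphi)\big)+\frac{bW''(u)}\eps\,g^2\varphi^2 .
\]
Let $e_i$ be an orthonormal basis of the range of $O$, and write $u_i=\partial_iu$. Differentiate the equation weakly along $e_i$, test with $u_i\varphi^2$, and sum over $i$. In the term containing $\partial_ib$, replace $W'(u)/\eps$ by $\eps b^{-1}\dv K_p$. Subtracting the result from the inequality above, and using $\sum_iu_iDu_i=g\,Dg$, we find
\begin{equation}\label{eq:master}
\eps\int_{\{g>0\}}g^2\sum_iK_{pp}(D\omega_i,D\omega_i)\,\varphi^2
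\leq\eps\int g^2K_{pp}(D\varphi,D\varphi)-J ,
\end{equation}
where
\[
J=\eps\sum_i\int K_{pX_i}\cdot D(u_i\varphi^2)+\frac{\partial_ib}b\,(\dv K_p)\,u_i\varphi^2 .
\]
By \eqref{eq:hess},
\[
J=\frac\eps2\int c(X,\nu)\,\varphi^2\,\partial_\nu(\rho^2)\,dX
+O\Big(\int\big(\varphi^2|D\nu|+|\varphi||D\varphi|+\varphi^2\big)\,d\mu\Big),
\]
where $c$ is smooth (on each side of $\Gamma$, in the boundary case). We integrate the first term by parts, using the vector field $c\varphi^2\rho^2\nu$. This field is of class $W^{1,1}$ on each side, and it is tangent to $\Gamma$ along $\Gamma$, so no boundary term appears. The result is of the same order as the second term. Hence
\[
|J|\leq C\|\varphi\|\,\|\varphi D\nu\|+C\mathcal R .
\]

If $O$ is the identity then $\omega=\nu$. Since $K_{pp}$ is uniformly positive, \eqref{eq:master} gives \eqref{eq:SZ}. It follows that $|J|\leq C\mathcal R$ for either choice of $O$. Then \eqref{eq:sharp} follows as well, since under its hypotheses $K_{pp}=I+O(r)$ on $\spt\varphi$. If $O=S$, then $g^2=\frac12\rho^2|P-S|^2$ and $g\,D\omega=\rho\,\Pi_SD\nu$. This gives \eqref{eq:tang}.
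\end{proof}

\subsection{Equipartition and convergence of level sets}

\begin{lem}\label{lem:equi}
The discrepancies $\xi=\eps F(X,Du)^2/2-W(u)/\eps$ tend to zero in $L^1_{\rm loc}$. For compact $U'\subset U$ and small $\eta$, with $C$ depending also on $U'$ and on the energy bound,
\begin{equation}\label{eq:tail}
\limsup_j\int_{U'\cap\{|u|\geq1-\eta\}}\mathsf e\leq C\eta .
\end{equation}
\end{lem}

\begin{proof}
Let $\psi(t)=t\mp1$ for $\pm t\geq1-\eta$, and let $\psi$ be linear in between. Test the equation with $\psi(u)\varphi^2$. For $|t|\geq1-\eta$ we have $\psi'=1$ and $W'\psi\geq cW$. For $|t|<1-\eta$ we have $|\psi'|\leq2\eta$ and $W'\psi\geq-C\eta W$. The term containing $D\varphi$ is $O(\eps^{1/2})$. This proves \eqref{eq:tail}.

By \eqref{eq:hess} and \eqref{eq:normal}, the terms containing $\partial_\nu\rho$ cancel in $D\xi$, and $|D\xi|\leq C\eps\rho^2(1+|D\nu|)$. By \eqref{eq:SZ}, the $\xi$ are bounded in $W^{1,1}_{\rm loc}$, hence locally equi-integrable. The set $\{|u|<1-\eta\}$ has measure $O(\eps)$, so the integral of $|\xi|$ over it tends to zero. Now use \eqref{eq:tail} and let $\eta\to0$.
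\end{proof}

By the lemma, $\eps^{1/2}F(X,Du)-\eps^{-1/2}w(u)\to0$ in $L^2_{\rm loc}$. The coarea formula then shows that, for continuous compactly supported $\Phi(X,P)$,
\begin{equation}\label{eq:limits}
\int\Phi\,d\mu\to c_W\int\frac{\Phi}{F(X,\nu)}\,d\|V\|,\qquad
\int\Phi\,\mathsf e\,dX\to c_W\int\Phi\,\bF(X,\nu)\,d\|V\| .
\end{equation}
Testing the equation with $Y\cdot Du$, for a vector field $Y\in C^1_c$, gives
\begin{equation}\label{eq:stress}
\int\mathsf e\,\dv Y-\eps K_{p_l}\,\partial_iu\,\partial_lY_i+\mathsf e_X\cdot Y=0 ,
\end{equation}
where $\mathsf e_X$ is the derivative of the integrand in its explicit dependence on $X$. Passing to the limit, we see that $V$ is $F$-stationary in the interior case, and off $\Gamma$ in the boundary case. In both cases, with $C$ independent of $Y$,
\begin{equation}\label{eq:firstvar}
\Big|\int\big(\bF\dv Y-\nu_i\bF_{p_l}\partial_lY_i\big)\,d\|V\|\Big|\leq C\int|Y|\,d\|V\| .
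\end{equation}

Fix $\delta\in(0,1/4]$, and let $z$ increase smoothly from $0$ to $1$ on $[1-2\delta,1-\delta]$. On $\{|u|<1\}$ define
\[
\zeta=z\big(\eps F(X,Du)/w(u)\big).
\]

\begin{lem}\label{lem:levels}
After passing to a subsequence, the following hold for almost every $t\in(-1,1)$. We have $\zeta_j|M_{j,t}|\to V$ and, for each compact $U'\subset U$,
\[
\Hc^n(M_{j,t}\cap U'\cap\{\zeta_j<1\})+\int_{M_{j,t}\cap U'}|\nabla\zeta_j|\to0 .
\]
\end{lem}

\begin{proof}
Let $\mathcal J=[-1+\eta,1-\eta]$ and $\mathcal B=U'\cap\{u\in\mathcal J,\ \zeta<1\}$. Constants may now depend on $\eta$, $\delta$, $U'$ and the energy bound. On $\mathcal B$ we have $\rho\leq C/\eps$ and $|\xi|\geq c/\eps$. So Lemma~\ref{lem:equi} gives $|\mathcal B|=o(\eps)$, and therefore $\int_{\mathcal B}\rho\to0$ and $\mu(\mathcal B)\to0$. On $\{u\in\mathcal J,\ \zeta>0\}$ we have $\rho\geq c/\eps$. Furthermore, by \eqref{eq:hess} and \eqref{eq:normal}, on $U'\cap\{u\in\mathcal J\}$,
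\[
|P\,D\zeta|\leq C(1+|D\nu|)\,1_{\mathcal B\cap\{\zeta>0\}},\qquad
|\partial_\nu\zeta|\leq C(\eps^{-1}+|D\nu|)\,1_{\mathcal B\cap\{\zeta>0\}} .
\]
By the coarea formula, the integral over $t\in\mathcal J$ of the quantity in the statement is at most
\[
\int_{\mathcal B}\rho\,dX+C\int_{\mathcal B}(1+|D\nu|)\,d\mu .
\]
This tends to zero by \eqref{eq:SZ}.

Next let $\Phi(X,P)$ be of class $C^1$ and supported over $U'$, and put $\mathsf m_j(t)=\int_{M_{j,t}}\zeta\Phi$. For $\chi\in C^1_c(\mathcal J)$,
\[
\int\chi'\,\mathsf m_j\,dt=\int D(\chi(u))\cdot\nu\,\zeta\Phi\,dX=-\int\chi(u)\dv(\zeta\Phi\nu)\,dX .
\]
So the total variation of $\mathsf m_j$ in the interior of $\mathcal J$ is at most
\[
C\eps\int_{U'}(1+|D\nu|)\,d\mu+C|\mathcal B|/\eps ,
\]
which tends to zero. As $\eta$ is arbitrary, there are constants $\bar{\mathsf m}_j$ with $\mathsf m_j-\bar{\mathsf m}_j\to0$ in $L^1_{\rm loc}(-1,1)$. By the definition of $V_j$ and by \eqref{eq:tail}, $\bar{\mathsf m}_j\to V(\Phi)$. Letting $\Phi$ run through a countable dense family, we obtain a subsequence with the stated properties.
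\end{proof}

\subsection{The limit belongs to the class $\Sc_{\lambda,\kappa}$}

\begin{prop}\label{prop:class}
We have $V\in\Sc_{\lambda,\kappa}(U)$, where $\lambda$ and $\kappa$ depend only on $n$, $W$ and the coefficients. If $K(Z,p)=|p|^2/2$, $b(Z)=1$ and $\spt\varphi\subset B_r(Z)$ with $r$ small, then, with norms in $L^2(\|V\|)$,
\begin{equation}\label{eq:sharplimit}
\|A\varphi\|^2\leq(1+Cr)\|D\varphi\|^2+C\|\varphi\|\big(\|D\varphi\|+\|\varphi\|\big).
\end{equation}
\end{prop}

\begin{proof}
Where $\zeta>0$ we have $\eps\rho\geq(1-2\delta)w(u)/F(X,\nu)$. So for any functions $\Upsilon_j\geq0$, the coarea formula and Fatou's lemma give
\begin{equation}\label{eq:fatou}
(1-2\delta)\int_{-1}^1w(t)\,\liminf_j\Big(\int_{M_{j,t}}\frac{\zeta_j\Upsilon_j}{F(X,\nu)}\Big)dt
\leq\liminf_j\int\Upsilon_j\,d\mu_j .
\end{equation}
The second fundamental form of a level set is the tangential part of $D\nu$.

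\smallskip
\textit{Step 1: (S1) and integrality.}
Take $\delta=1/4$ and $\Upsilon_j=|D\nu|^2\varphi^2$. By \eqref{eq:SZ}, \eqref{eq:limits} and Lemma~\ref{lem:levels}, for some level $t$ a subsequence of $(M_{j,t},\zeta_j)$ is an embedded approximation in $\{\varphi\neq0\}$ that satisfies the bound in (S1). By the coarea formula, on any compact subset we can choose $s_j\in(1/2,1)$ such that the perimeter of $\{\zeta_j>s_j\}$ in $M_{j,t}$ tends to zero. The integral varifolds $|M_{j,t}\cap\{\zeta_j>s_j\}|$ then have bounded first variation and converge to $V$. So $V$ is integral, by Allard's compactness theorem.

The same choice of $\Upsilon_j$, with $\delta\to0$, together with \eqref{eq:sharp} and lower semicontinuity, gives \eqref{eq:sharplimit}.

\smallskip
\textit{Step 2: (S2).}
Let $\Psi=P\,\bF_{pp}(X,\nu)P+\nu\otimes\nu$. This is even in $\nu$, Lipschitz and uniformly positive definite. The integrand in \eqref{eq:firstvar} involves only tangential derivatives of $Y$. On an approximating hypersurface, the anisotropic first variation formula applied to $\zeta_jY$ gives
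\[
\Big|\int_{M_j}\zeta_j\big(\bF\dv Y-\nu_i\bF_{p_l}\partial_lY_i-\tr(\Psi A_j)\,\nu\cdot Y\big)\Big|
\leq C\int_{M_j}(\zeta_j+|\nabla\zeta_j|)\,|Y| .
\]
Passing to the limit and comparing with \eqref{eq:firstvar}, we get $|\tr(\Psi A)|\leq C$ almost everywhere.

\smallskip
\textit{Step 3: (S3).}
Let $\chi(P)\in[0,1]$ be continuous and vanish near $S$. For $s>0$ take
\[
\Upsilon_j=\big(\chi(P)|\Pi_SD\nu|^2+s|D\nu|^2\big)\varphi^2
\]
in \eqref{eq:fatou}. The second term ensures that a sequence of level sets realising a finite lower limit is an embedded approximation in $\{\varphi\neq0\}$, so lower semicontinuity applies. Use \eqref{eq:SZ} and \eqref{eq:tang}, let $s\to0$, and let $\chi$ increase to the indicator of $\{P\neq S\}$. We obtain
\[
\int_{\{P\neq S\}}|\Pi_SA|^2\varphi^2\,d\|V\|
\leq C\int|P-S|^2|D\varphi|^2\,d\|V\|+C\|\varphi\|\big(\|D\varphi\|+\|\varphi\|\big).
\]
On $\{P=S\}$ we have $A=0$ almost everywhere. Where $P\neq S$, choose an orthonormal basis of $P$ whose first vector is parallel to $Pe$. Since $A$ is symmetric, $|\Pi_SA|$ controls all its entries except $A_{11}$. As $\Psi_{11}\geq c$, Step 2 gives $|A_{11}|\leq C(|\Pi_SA|+1)$. So $|A|^2\leq C(|\Pi_SA|^2+1)$, and (S3) follows.
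\end{proof}

\section{Proof of the regularity theorems}\label{sec:proofs}

Let $u_j$ satisfy (a) and (b) of Theorem~\ref{thm:aniso}. Pass to a subsequence along which $V_j\to V$, and along which $\mathsf e\,dX$ and $|\xi|\,dX$ converge as Radon measures.

\subsection{Reduction to the stable case}\label{sec:index}

We localise as in \cite{Gua} and \cite[Section 7]{BW}. Let $\mathcal Z$ be the set of points $Z$ such that, in each neighbourhood of $Z$, $u_j$ is unstable for all large $j$. Test functions with disjoint supports are orthogonal for the second variation, so $\mathcal Z$ has at most $k_0$ points. Every other point has a neighbourhood in which a subsequence is stable, and there Section~\ref{sec:AC} applies to $V$.

The limit $\mathsf e_\infty$ of the energy measures has no atoms. To see this, note that the tensor paired with $DY$ in \eqref{eq:stress} has trace $(n+1)\mathsf e-2\eps K\geq\mathsf e$. Taking $Y=\varphi(X)(X-Z)$, with $\varphi$ a cut-off function between $B_s(Z)$ and $B_{2s}(Z)$, we get
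\[
\mathsf e_\infty(\{Z\})\leq C\,\mathsf e_\infty\big(\overline B_{2s}(Z)\setminus\{Z\}\big)+Cs .
\]
The right side tends to zero with $s$. Hence the discrepancy tends to zero in $L^1_{\rm loc}$ across $\mathcal Z$ as well. So $V$ is integral, and the conclusions drawn from \eqref{eq:stress} hold in every chart.

\subsection{Proof of Theorem~\ref{thm:aniso}}

Let $\Sigma$ be the union of $\mathcal Z\cap\spt\|V\|$ and the set of points outside $\mathcal Z$ that are not sheeted points, in any chart. The assertions about its size follow from Proposition~\ref{prop:class} and Theorem~\ref{thm:abstract}(i).

Near any other point of the support, $V$ is a sum of graphs of ordered Lipschitz functions $u_i\in W^{2,2}$. The anisotropic mean curvature of the $i$th graph is a function of $(x,u_i,Du_i,D^2u_i)$. So the mean curvatures of the $i$th and $l$th graphs agree almost everywhere on $\{u_i=u_l\}$. Since the sum is $F$-stationary, each of them vanishes almost everywhere. Thus each $u_i$ is a Lipschitz weak solution of the $F$-minimal surface equation, and is smooth by the De Giorgi--Nash and Schauder theories. By the strong maximum principle, any two of the graphs are disjoint or equal. This proves (i).\qed

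\subsection{Proof of Theorem~\ref{thm:neumann}}

In boundary charts we work with the reflected limit, still denoted by $V$. At a given point $Z$ we use coordinates in which the metric is Euclidean at $Z$, and Fermi coordinates if $Z\in\partial N$.

\smallskip
\textit{Step 1: monotonicity.}
Since the coefficients are Lipschitz, \eqref{eq:firstvar} implies
\[
|\delta V(Y)|\leq C\int\big(|Y|+|X-Z||DY|\big)\,d\|V\| .
\]
As in \cite[Section 5]{SS}, this gives the monotonicity formula up to a factor $e^{Cr}$. So the mass ratios are locally bounded, the density is upper semicontinuous, and tangent cones exist and are stationary cones. Almgren's stratification theorem (see \cite{Whi}) therefore applies. It states that, outside a set of dimension $\leq d$, each point has a tangent cone that is invariant under translations along a subspace of dimension $d+1$. For $d<0$ the exceptional set is empty.

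\smallskip
\textit{Step 2: removal of $\mathcal Z$.}
Let $Z\in\mathcal Z$. There is a ball $B$ about $Z$ such that, near each compact subset of $B\setminus\{Z\}$, some subsequence of $(u_j)$ is stable. Otherwise we would find $k_0+1$ disjoint annuli in each of which $u_j$ is unstable for all large $j$. So $V\in\Sc_{\lambda,\kappa}(B\setminus\{Z\})$, and \eqref{eq:sharplimit} holds for test functions that vanish near $Z$.

Since $\|V\|(B_s(Z))\leq Cs^n$ and $n\geq2$, there are cut-off functions $\eta_i$ that vanish near $Z$, equal $1$ outside $B_{1/i}(Z)$, and satisfy $\|D\eta_i\|\to0$. Use $\varphi\eta_i$ as test function. In (S1), also replace $\zeta_j$ by $((2\eta_i-1)^+)^2\zeta_j$ and take a diagonal sequence. This shows that $V\in\Sc_{\lambda,\kappa}(B)$, and that \eqref{eq:sharplimit} holds in $B$.

\smallskip
\textit{Step 3: tangent cones.}
Let $\mathcal C$ be the set of stationary cones in $\Sc_{\lambda,0}(\R^{n+1})$ that satisfy $\|A\varphi\|\leq\|D\varphi\|$ for all $\varphi\in C^1_c(\R^{n+1})$. By Theorem~\ref{thm:abstract}(ii) and \eqref{eq:sharplimit}, it contains all tangent cones of $V$, and all tangent cones of its own members. Extending test functions to be constant along normals, we see that the smooth embedded part of a member of $\mathcal C$ is stable.

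Suppose that $\mathcal C$ contains a cone that is not a multiple of a hyperplane. Choose one whose subspace of translation invariance has the largest dimension, say $n-m$. Off that subspace all its tangent cones are hyperplanes. So it is smooth and embedded there, by Remark~\ref{rem:tangent} and the argument used for Theorem~\ref{thm:aniso}(i). If $m=1$ then $A=0$, contrary to Corollary~\ref{cor:cross}. The values $2\leq m\leq6$ are excluded by Simons' theorem on stable cones with smooth links \cite{Sms}. Hence $m\geq7$.

By Step 1 and Remark~\ref{rem:tangent}, the set $\Sigma$ of points of the support at which no tangent cone is a hyperplane is empty for $n\leq6$, and has dimension $\leq n-7$ otherwise. Step 4 shows that $V$ has the asserted form near every other point of the support, and in particular that $\Sigma$ is closed.

\smallskip
\textit{Step 4: the sheets.}
At interior points we argue as for Theorem~\ref{thm:aniso}. Let $Z\in\partial N\cap\spt\|V\|\setminus\Sigma$, and let $S$ be a tangent plane at $Z$. It is invariant under the reflection, so either $S\perp\Gamma$ or $S=\Gamma$. Near $Z$, write $V$ as a sum of graphs of ordered Lipschitz functions $u_i\in W^{2,2}$ over $S$. As before, each graph has zero mean curvature almost everywhere off $\Gamma$.

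Suppose that $S\perp\Gamma$. The reflection preserves the order of the sheets, so each $u_i$ is even. On a half-ball it is therefore a Lipschitz weak solution of the minimal surface equation with the natural boundary condition. It is smooth up to the boundary, and its graph meets $\partial N$ orthogonally. By the strong maximum principle and Hopf's boundary point lemma, any two of the graphs are disjoint or equal. This is alternative (i).

Suppose that $S=\Gamma$. The reflection reverses the order of the sheets, so $u_i=-u_{Q+1-i}$. The original limit interface is therefore a sum, with constant positive weights, of those graphs that lie in $N$. Because the $u_i$ belong to $W^{2,2}$, its first variation with respect to arbitrary vector fields, tangent to $\partial N$ or not, is absolutely continuous with respect to its weight. We now use the following theorem of Li, Parise and Sarnataro \cite{LPS2}:
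\begin{quote}
\emph{For solutions of the Allen--Cahn equation with the Neumann condition, with bounded energy and Morse index, the first variation of the limit interface is singular with respect to its weight measure.}
\end{quote}
So the first variation vanishes near $Z$. As before, each of these graphs then has zero mean curvature almost everywhere, on $\partial N$ as well as off it. They are therefore smooth and minimal, and any two are disjoint or equal. This is alternative (ii).\qed

\begin{thebibliography}{DDL24}

\bibitem[All72]{All72} W. K. Allard, {\it On the first variation of a varifold}, Ann. of Math. (2) 95 (1972), 417--491.

\bibitem[All83]{All83} W. K. Allard, {\it An a priori estimate for the oscillation of the normal to a hypersurface whose first and second variation with respect to an elliptic integrand is controlled}, Invent. Math. 73 (1983), 287--331.

\bibitem[AFP00]{AFP} L. Ambrosio, N. Fusco, D. Pallara, {\it Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

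\bibitem[BLPS26]{BLPS} C. Bellettini, M. M.-C. Li, D. Parise, L. Sarnataro, {\it Regularity and compactness theory of stable free-boundary minimal hypersurfaces}, arXiv:2610.09596.

\bibitem[BW19]{BW} C. Bellettini, N. Wickramasekera, {\it Stable prescribed-mean-curvature integral varifolds of codimension $1$: regularity and compactness}, arXiv:1902.09669.

\bibitem[DD24]{DD} G. De Philippis, A. De Rosa, {\it The anisotropic min-max theory: existence of anisotropic minimal and CMC surfaces}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[DDL24]{DDL} G. De Philippis, A. De Rosa, Y. Li, {\it Existence and regularity of min-max anisotropic minimal hypersurfaces}, arXiv 2024.

\bibitem[DRP25]{DRP} A. De Rosa, A. Pigati, {\it Anisotropic min-max via phase transitions}, arXiv 2025.

\bibitem[FS25]{FS} E. Florit-Simon, J. Serra, {\it On stable solutions to the Allen--Cahn equation with bounded energy density in $\R^4$}, arXiv 2025.

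\bibitem[Gua18]{Gua} M. A. M. Guaraco, {\it Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018), 91--133.

\bibitem[Hut86]{Hut} J. E. Hutchinson, {\it Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986), 45--71.

\bibitem[LPS24]{LPS1} M. M.-C. Li, D. Parise, L. Sarnataro, {\it Boundary behavior of limit-interfaces for the Allen--Cahn equation on Riemannian manifolds with Neumann boundary condition}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem[LPS26]{LPS2} M. M.-C. Li, D. Parise, L. Sarnataro, {\it Boundary behaviour of stable Allen--Cahn limit-interfaces in Riemannian manifolds}, arXiv:2610.04833.

\bibitem[Man96]{Man} C. Mantegazza, {\it Curvature varifolds with boundary}, J. Differential Geom. 43 (1996), 807--843.

\bibitem[Mor91]{Mor} F. Morgan, {\it The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}, Math. Ann. 289 (1991), 341--354.

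\bibitem[SS81]{SS} R. Schoen, L. Simon, {\it Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem[SSA77]{SSA} R. Schoen, L. Simon, F. J. Almgren, {\it Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977), 217--265.

\bibitem[Sim83]{Sim} L. Simon, {\it Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. 3, Canberra, 1983.

\bibitem[JSim68]{Sms} J. Simons, {\it Minimal varieties in Riemannian manifolds}, Ann. of Math. (2) 88 (1968), 62--105.

\bibitem[SZ98]{SZ} P. Sternberg, K. Zumbrun, {\it A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces}, J. Reine Angew. Math. 503 (1998), 63--85.

\bibitem[Ton05]{Ton} Y. Tonegawa, {\it On stable critical points for a singular perturbation problem}, Comm. Anal. Geom. 13 (2005), 439--459.

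\bibitem[TW12]{TW} Y. Tonegawa, N. Wickramasekera, {\it Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012), 191--210.

\bibitem[Whi97]{Whi} B. White, {\it Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.

\bibitem[Wic14]{Wic} N. Wickramasekera, {\it A general regularity theory for stable codimension $1$ integral varifolds}, Ann. of Math. (2) 179 (2014), 843--1007.

\end{thebibliography}

\end{document}
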